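\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\UC}{\mathcal{UC}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\kb}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\em Proof:}\quad}
\newcommand{\done}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Spanning trees, activity words and mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Khovanov complex of a link diagram retracts to a complex generated by the spanning trees of its Tait graph. We give an integral formula for the differential whose reduction mod $2$ is determined by the activity words of the trees. We show that over $\Z$ the activity words cannot determine the differential, even if the link components are recorded. Indeed, there are links related by a component-preserving mutation whose integral Khovanov homologies differ, although their reduced homologies agree over every field.
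\end{abstract}
\maketitle

\section{Introduction}

Khovanov \cite{Kh1} associated to an oriented link bigraded abelian groups $H^{i,j}$ that categorify the Jones polynomial. A basepoint gives reduced groups $\widetilde H^{i,j}$ \cite{Kh2}. Champanerkar and Kofman \cite{CK1}, and independently Wehrli \cite{W1}, showed that the Khovanov complex of a connected diagram retracts to a complex generated by the spanning trees of the Tait graph. The generators and their gradings are read from the activity words of the trees, but the differential is defined only indirectly.

In \cite{CK2}, Champanerkar and Kofman asked whether the activity words also determine the differential. They proved that the words determine the $E_2$--term of the spanning tree spectral sequence. Mutant diagrams have the same activity words, so the question is tied to mutation invariance. A mutation that does not preserve components can change Khovanov homology \cite{W2}. It has been conjectured since \cite{BN3} that a component-preserving mutation cannot.

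We answer the question both mod $2$ and over $\Z$. First we strengthen the main theorem of \cite{CK1}. We construct a spanning tree complex over $\Z$ whose differential, mod $2$, is a sum of products of determinants read from the activity words (Theorem \ref{intrinsic}). We then show that no integral differential has such a description. There are four-component links, related by a component-preserving mutation, whose integral Khovanov homologies have different $5$--torsion (Theorem \ref{mutant}). This disproves the conjecture over $\Z$, for both reduced and unreduced homology. The main idea is that a dot on a closed component of a tangle can detect a rotation that the complex of the tangle does not. A connected sum converts this difference into torsion. Our examples are links, and we do not settle the conjecture for knots.

Banerjee, Chakraborty and Das \cite{BCD} made the integral differential explicit using a Morse matching on enhanced spanning subgraphs, which involves the faces of the planar embedding. Theorem \ref{intrinsic} also uses a Morse matching, in a basis suggested by Bloom's mutation-invariant description of odd Khovanov homology \cite{Bl}. Roberts \cite{R} and Jaeger \cite{J} gave a different explicit spanning tree complex, which is singly graded and defined over a field of rational functions of characteristic $2$.

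Mutation invariance mod $2$ is due to Bloom \cite{Bl} and Wehrli \cite{W3}. The strongest result for other coefficients is that of Kotelskiy, Watson and Zibrowius \cite{KWZ2}: over any field, reduced Khovanov homology is invariant under component-preserving mutation, provided the marked component meets the Conway sphere. Theorem \ref{mutant} shows that their theorem does not extend to $\Z$. We use their algebra for four-ended tangles \cite{KWZ1}. The use of connected sums to produce torsion follows Mukherjee and Sch\"utz \cite{MS}. The only machine computation we rely on is the published complex of the torus knot $T(5,6)$ \cite{ILM}.

\section{Spanning trees and enhanced states}

Let $D$ be a connected link diagram with a basepoint. Let $G$ be its Tait graph, with ordered edges. An edge is positive if its $A$--smoothing joins the shaded regions. We identify a Kauffman state with the set $S$ of edges whose smoothing joins the shaded regions. Thus the Khovanov differential $d$ removes a positive edge from $S$ or adds a negative one.

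Let $T$ be a spanning tree. An edge is {\em live} if it is lowest in its fundamental cut (if it lies in $T$) or in its fundamental cycle (if not). Otherwise it is {\em dead}. The {\em activity word} of $T$ assigns $L$ or $D$ to a live or dead edge in $T$, and $\ell$ or $d$ to a live or dead edge outside $T$. Negative edges carry a bar. The set of activity words determines all the trees and all the signs. As in \cite{CK1}, $\C(D)$ is freely generated by the trees, with
$$u(T)=\#L-\#\ell-\#\bar L+\#\bar\ell,\qquad v(T)=\#L+\#D,$$
and the unreduced version $\UC(D)$ has two generators for each tree.

Let $\Lambda(T)$ be the set of live edges. Smoothing the dead edges as in the state $T$ gives a twisted unknot $U(T)$. These unknots are the leaves of a skein resolution tree \cite[Theorem 2]{CK1}. Hence every state is uniquely a symmetric difference $S=T\sd Q$ with $Q\subset\Lambda(T)$. The crossings of $U(T)$ are nugatory, so $S$ has $|Q|+1$ loops, and the edges of $Q$ join these loops in the pattern of a tree. Order the leaves by taking each $A$--branch first. Then changing a dead edge from $A$ to $B$ always leads to a later spanning tree.

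The state $S$ contributes $\Z[X_a]/(X_a^2,X_*)$ to the reduced complex $\widetilde C(D)$. Here $a$ runs over the loops of $S$, and $*$ is the marked loop. Call a live edge {\em splitting} if its letter is $L$ or $\bar\ell$, and {\em merging} if it is $\ell$ or $\bar L$. If $e\in Q$ joins loops $a$ and $b$, with $a$ farther from $*$, put
$$z_e=X_a+X_b\ \text{ for $e$ splitting},\qquad z_e=X_a-X_b\ \text{ for $e$ merging}.$$
The products $z_R=\prod_{e\in R}z_e$ for $R\subset Q$ are unitriangular with respect to the monomials in the $X_a$, so they form a basis. We write this basis element as $(T,Q,R)$.

\begin{lemma}\label{live}
The nonzero components of $d$ along a live edge $e$ are
\begin{align*}
(T,Q,R)&\mapsto\pm(T,Q\cup e,R\cup e)&&\text{if $e$ is splitting and } e\notin Q,\\
(T,Q,R)&\mapsto\pm(T,Q\setminus e,R)&&\text{if $e$ is merging and } e\in Q\setminus R.
\end{align*}
\end{lemma}
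\pf A merge identifies $X_a$ with $X_b$. It kills $z_e$ and preserves the other $z_f$. A split takes any lift of an element and multiplies it by $X_a+X_b=z_e$. \done

Let $\gamma_T=(T,\Lambda(T),\{\text{merging edges}\})$. A generator $(T,Q,R)$ has three possible positions at a live edge $e$: $e\notin Q$, $e\in Q\setminus R$ or $e\in R$. One of these is the position of $\gamma_T$. The other two are the source and target of the arrow in Lemma \ref{live}.

\begin{defn}\label{ladder}
Match each generator $(T,Q,R)\neq\gamma_T$ along the lowest edge at which it differs from $\gamma_T$. Write matched pairs as $g\to g^+$. A {\em ladder} from $T$ to $T'$ is a sequence
$$\gamma_T=g_0,\ g_1^+,\ g_1,\ \ldots,\ g_n^+,\ g_n,\ g_{n+1}^+=\gamma_{T'}\qquad(n\geq0)$$
in which the state of $g_{i+1}^+$ is obtained from that of $g_i$ by changing one dead edge from $A$ to $B$.
\end{defn}

The term is borrowed from \cite{CK2}. Our ladders are defined by the activity words alone.

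\section{Spanning tree differential}

For a state $T'\sd Q'$, an edge $f$ and an edge $e\in Q'$, define $m(f,e)\in\Z/2$ as follows. If $f\in Q'$, then $m(f,e)=1$ exactly when $f=e$. If $f\notin Q'$, then $m(f,e)=1$ exactly when $T'\sd\{e,f\}$ is a spanning tree.

Suppose the state of $g'=(T',Q',R')$ is obtained from that of $g=(T,Q,R)$ by changing a dead edge $f$ from $A$ to $B$. Put $\widehat R=R$ if $|Q'|<|Q|$, and $\widehat R=R\cup f$ otherwise. Define
$$[g:g']=\det\big(m(r,e)\big)_{r\in\widehat R,\ e\in R'},$$
with $[g:g']=0$ if the matrix is not square.

\begin{thm}\label{intrinsic}
For a connected link diagram $D$, the sum over ladders
\begin{equation}\label{formula}
\kb{\del T,T'}=\sum(-1)^n\prod_{i=0}^n\kb{dg_i,g_{i+1}^+}\prod_{i=1}^n\kb{dg_i,g_i^+}
\end{equation}
defines a differential of bi-degree $(-1,-1)$ that makes $\C(D)$ a deformation retract of $\widetilde C(D)$. Moreover,
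\begin{equation}\label{modtwo}
\kb{\del T,T'}\equiv\sum\prod_{i=0}^n[g_i:g_{i+1}^+]\pmod 2,
\end{equation}
so the matrix of $\del$ mod $2$ is determined by the activity words. Likewise, $\UC(D)$ is a deformation retract of the unreduced complex, with a differential that mod $2$ is two copies of (\ref{modtwo}).
\end{thm}

\pf We use algebraic Morse theory \cite{Sk}. Suppose a matching of basis elements has incidence numbers $\pm1$ and no closed gradient path. Then the complex retracts to one generated by the unmatched elements, whose differential is the signed sum over gradient paths.

Let $g\to g^+$ be matched along $e$. Any other arrow from $g$ along a live edge changes an edge higher than $e$. So it ends at the source of a matched pair, where a gradient path can neither continue nor end. No arrow along a live edge leaves $\gamma_T$. Thus gradient paths alternate between dead edges and matched pairs. Each dead edge leads to a later tree, so no path is closed, and the paths between unmatched generators are the ladders. This proves (\ref{formula}).

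The element $\gamma_T$ generates the homology of $\widetilde C(U(T))$, so the gradings are those of \cite{CK1}. Equation (\ref{modtwo}) follows from Lemma \ref{minor} below.

In the unreduced complex use the basis $z_R,\ X_*z_R$. The arrows of Lemma \ref{live} commute with $X_*$, so the same matching applies. The proof of Lemma \ref{minor} shows that, mod $2$, the $z_R$ and the $X_*z_R$ span isomorphic subcomplexes. \done

\begin{lemma}\label{minor}
For $g,g'$ as above, $\kb{dg,g'}\equiv[g:g']\pmod 2$.
\end{lemma}
\pf Work mod $2$. For any edge $r$, let $z_r$ be the sum of the variables on the two arcs of the smoothing at $r$. The group of the state $S'=T'\sd Q'$ is the exterior algebra on the $z_e$ with $e\in Q'$. A merge at $f$ sends each $z_r$ to $z_r$. A split does the same and multiplies by $z_f$. So it suffices to show that $z_r=\sum_{e\in Q'}m(r,e)z_e$ in $S'$ for $r\notin Q'$.

Going once around a shaded region, we step from one arc of a smoothing to the other exactly at the edges in $S'$. Hence the sum of $z_e$ over the edges of $S'$ in any cut is zero. Similarly, the unshaded regions show that the sum of $z_e$ over the edges outside $S'$ in any cycle is zero. Apply this to the fundamental cut of $r$ if $r\in T'$, and to its fundamental cycle otherwise. The edges that occur are $r$ and those $e\in Q'$ for which $T'\sd\{e,r\}$ is a tree. \done

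\section{Mutant diagrams}

Label the ends of a tangle $nw,ne,sw,se$, and write $+$ for horizontal sum. Let $V_n$ be the column of $|n|$ vertical half twists. For $n>0$, its all--$A$ state is two vertical arcs. The tangle $Y_0=V_2+V_{-2}$ has one closed component $C$. Let $Y$ be $Y_0$ stacked on top of $V_3$, and let
$$\Theta=Y+V_3.$$
The strands of $\Theta$ join $nw$ to $ne$ and $sw$ to $se$.

\begin{defn}
Let $D_+$ be obtained by gluing $\Theta$ to the mirror image of a second copy of $\Theta$ along corresponding ends. Let $D_-$ be obtained in the same way, after rotating the second copy by $\pi$ about its vertical axis. The basepoint is $nw$, and $C'$ is the closed component of the second copy. For knots $J,J'$, let $D_\pm(J,J')$ be obtained by tying $J$ into $C$ and $J'$ into $C'$.
\end{defn}

The rotation takes each strand to itself, so this mutation preserves components. We reverse all orientations in the rotated tangle, so every crossing keeps its sign. Mutation preserves the signed cycle matroid of the Tait graph \cite[Section 3]{CK2}. So, with corresponding edge orders, $D_+(J,J')$ and $D_-(J,J')$ have the same activity words.

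\begin{thm}\label{mutant}
There are $J,J'\in\{\text{unknot},\,T(2,3),\,T(5,6)\}$ such that the reduced integral Khovanov homologies of $D_+(J,J')$ and $D_-(J,J')$ have different numbers of $\Z/5$ summands in some bi-degree. The same holds for unreduced homology, either for this pair or after tying a trefoil at the basepoint.

Hence no differential that computes integral Khovanov homology on $\C(D)$ or $\UC(D)$ is determined by the activity words, even given the components that meet at each crossing and the marked component.
\end{thm}

Let $\Bbbk=\Z_{(5)}$, $\F=\Z/5$ and $\A=\Bbbk[X]/(X^2)$. Let $K_j$ be the two-term complex $\A\xrightarrow{5^jX}\A$. Dots on $C$ and $C'$ give two commuting actions of $\A$ on $\widetilde C(D_\pm)\otimes\Bbbk$. For complexes $K,K'$ of free $\A$--modules, let
$$\Xi_\pm(K,K')=\widetilde C(D_\pm)\otimes_{\A}K\otimes_{\A}K',$$
with $K$ attached at $C$ and $K'$ at $C'$. The following is proved in Section \ref{tangles}.

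\begin{prop}\label{jump}
In some bi-degree, the homology of $\Xi_-(K_1,K_1)$ has one more $\Z/5$ summand than that of $\Xi_+(K_1,K_1)$.
\end{prop}

\noindent{\em Proof of Theorem \ref{mutant}:}\quad
By the connected sum formula \cite{Kh2}, the reduced complex of $D_\pm(J,J')$ over $\Bbbk$ is $\Xi_\pm(C(J),C(J'))$. Here $C(J)$ is the unreduced complex of $J$. Let $\Delta(K,K')$ be the Laurent polynomial in two variables that counts the $\Z/5$ summands in the homology of $\Xi_-(K,K')$, minus those for $\Xi_+(K,K')$. It is additive in each argument, and grading shifts multiply it by monomials. It depends only on $K$ and $K'$ mod $25$, because the number of $\Z/5$ summands is the rank of the mod $5$ Bockstein map.

Up to shifts, the unknot has complex $\A$ and the trefoil has complex $\A\oplus K_0$. The universal complex of $T(5,6)$ is computed in \cite[Example 3.18]{ILM}. We use two consequences: its reduced homology has no $5$--torsion, and its unreduced homology has a $\Z/5$ summand (first found in \cite{BN2}).

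The complex $C(T(5,6))$ is the reduction mod $X^2$ of a free complex over $\Bbbk[X]$, whose reduction mod $X$ is the reduced complex. By the first fact, Gaussian elimination removes all constant terms from its differential. What remains is $Xd_1+X^2d_2+\cdots$, where $d_1$ is a matrix over $\Bbbk$ with $d_1^2=0$. Putting $d_1$ in Smith normal form shows that $C(T(5,6))$ is equivalent to a sum of shifts of $\A$ and of the $K_j$. By the second fact, $K_1$ occurs. For $j\geq2$, $K_j$ is a sum of two shifts of $\A$ mod $25$.

So mod $25$, the complexes of our three knots are related to $\A,K_0,K_1$ by a triangular matrix of Laurent polynomials with nonzero diagonal. If $\Delta$ vanished for all nine pairs $(J,J')$, then $\Delta(K_1,K_1)$ would vanish. This contradicts Proposition \ref{jump}.

Now take a pair whose reduced homologies differ. For either link, let $Z$ be the free $\Bbbk[X]$--complex at the basepoint, so that $Z/X$ is the reduced complex and $Z/X^2$ is the unreduced one. Up to shifts, tying in a trefoil replaces $Z/X^2$ by
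$$Z/X^2\ \oplus\ \mathrm{Cone}\big(X\colon Z/X^2\to Z/X^2\big).$$
This cone is quasi-isomorphic to the cone of $X^2=0$ on $Z/X$, which is two shifted copies of $Z/X$. So if the unreduced counts agree before adding the trefoil, they differ afterwards. \done

\begin{rmk}
By \cite{KWZ2}, the reduced homologies of $D_\pm(J,J')$ agree over every field. So they have the same rank and the same number of cyclic $5$--primary summands in each bi-degree. What changes is the order of those summands. The proof does not identify which of the nine pairs work.
\end{rmk}

\section{Tangle complexes}\label{tangles}

We use Bar-Natan's tangle complexes \cite{BN1,BN2} for the Frobenius algebra $\Bbbk[t][X]/(X^2-t)$. Let $\bullet$ denote two horizontal arcs and $\circ$ two vertical arcs. Let $\B$ be the endomorphism algebra of $\bullet\oplus\circ$ (compare \cite{KWZ1}). It is generated by the saddles $s$ and the central dots $X_{nw},X_{ne},X_{sw},X_{se}$. Put
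$$x=X_{ne}-X_{nw},\qquad y=X_{sw}-X_{nw},\qquad z=X_{nw}+X_{se}=s^2.$$
Then $x=0$ on $\bullet$, $y=0$ on $\circ$, $xs=ys=0$ and $2X_{nw}=z-x-y$. Rotation about the vertical axis sends $x$ to $-x$ and fixes $y$ and $s$. The differential, a saddle and a dot have bi-degrees $(1,0)$, $(0,-1)$ and $(0,-2)$.

We use the same symbol for a tangle and its complex, and we need three standard facts \cite{Kh1,BN1,KWZ1}.
\begin{enumerate}
\item[(a)] For $n>0$, $V_n$ is equivalent to
$$c_{-1}\xrightarrow{s}c_0\xrightarrow{y}c_1\xrightarrow{z}c_2\xrightarrow{y}\cdots\longrightarrow c_{n-1}.$$
Here $c_{-1}=\circ$ has bi-degree $(-1,-1)$, and $c_i=\bullet$ has bi-degree $(i,2i)$ for $i\geq0$. For $V_{-n}$ the arrows are reversed, and we again place $\circ$ in bi-degree $(-1,-1)$. With these gradings, $V_m$ stacked on $V_n$ is equivalent to $V_{m+n}$.
\item[(b)] Sliding a dot along a strand through a crossing changes its sign, up to homotopy.
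\item[(c)] Gluing a tangle $K$ to the mirror image of $K'$ gives the complex $\Hom(K',K)$, up to a shift determined by the crossing signs. A dot on $K'$ acts by precomposition.
\end{enumerate}

\begin{lemma}\label{ring}
Let $M=V_5+V_3$, and let $N$ be $V_1+V_3$ shifted by $(4,6)$. Then $\Theta\simeq M\oplus N$, and the dot on $C$ satisfies
$$2X_C\simeq\begin{pmatrix}-z&\beta\\ \alpha&z\end{pmatrix}.$$
The part of $\alpha\colon M\to N$ between $\bullet$ generators sends $c_4\otimes c_j$ to $\kappa\,c_0\otimes c_j$ for $j\geq 0$, where $\kappa\in\Bbbk^\times$ is a constant, and is zero otherwise.
\end{lemma}
\pf In $Y_0$, $X_C$ is the dot at the $ne$ end of $V_2$, where $2X_{ne}=z+x-y$. Let $\pi$ be the projection of $V_2$ onto $c_{-1}$ and $c_0$, and let $\eta=1-2\pi$. The reverse saddle $c_0\to c_{-1}$ is a null-homotopy of $z\pi$. Subtracting $2z\pi$ gives
$$2X_C\simeq\eta(z-x)-y.$$
Both $z-x=X_{nw}+X_{sw}$ and $y$ involve only the left ends, so this formula holds in $Y_0$.

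The two saddle arrows of $V_2$ and $V_{-2}$ form a Reidemeister II complex in $Y_0$. On it $\eta=-1$. Cancelling its $\circ$ terms leaves
$$Y_0\simeq\Big(\circ\xrightarrow{s}\bullet\xrightarrow{(y,y)}\bullet_a\oplus\bullet_b\xrightarrow{(y,-y)}\bullet\xrightarrow{s}\circ\Big).$$
Here $\eta=-1$ on the first two terms and on $\bullet_b$, and $\eta=1$ elsewhere. In the basis $\bullet_a\pm\bullet_b$, this is the sum of $V_2$ and of $V_{-2}$ shifted by $(4,6)$. The map $\eta$ exchanges the two new generators, so the off-diagonal entries $\alpha_0,\beta_0$ of $2X_C$ multiply them by $z$. On each summand $y$ is null-homotopic, and so is $z$ restricted to the two ends of the saddle arrow. Hence the diagonal entries are homotopic to $x$ and $-x$, and $\beta_0\alpha_0\simeq z^2$.

Stacking on $V_3$ fixes $x$. By (b), it takes $z$ to a map homotopic to $-y$. So $Y$ is equivalent to the sum of $V_5$ and of $V_1$ shifted by $(4,6)$. The map $2X_C$ has diagonal entries $x,-x$ and off-diagonal entries with $\beta_1\alpha_1\simeq y^2$. The generator $c_4$ of $V_5$ has bi-degree $(4,8)$, and the only $\bullet$ of the shifted $V_1$ has bi-degree $(4,6)$. So the component of $\alpha_1$ between them is a scalar $\kappa$. Inverting $y$ kills $\circ$ and $z$, and retracts $V_5$ to $c_4$. Thus $\beta_1\alpha_1\simeq y^2$ forces $\kappa$ to be a unit.

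Finally add $V_3$ on the right. By (b), the dot at the $ne$ end of $V_5$ or $V_1$ is homotopic to $-X_{sw}$. So the element $x$ of the first column becomes $-X_{sw}-X_{nw}=x-z$. The strand from $nw$ to $ne$ passes an even number of crossings in both $M$ and $N$, so $x\simeq0$ on each. \done

Let $\bar\B=\B/(X_{nw})$. Its basis consists of the two idempotents, the two saddles, and $z$ on each object, and $s^3=0$. For $\eps=\pm1$, let $K_\eps$ be the reduction to $\bar\B$ of $K$ (if $\eps=1$) or of its rotation (if $\eps=-1$). It is obtained by setting $y=z$ on $\bullet$ and $x=\eps z$ on $\circ$. By (c),
$$\widetilde C(D_\eps)\otimes\Bbbk\simeq\Hom(\Theta_\eps,\Theta_+),$$
up to a shift that is independent of $\eps$.

\begin{defn}
Let $W$ be a graded free module, $P$ a graded direct summand, and $\nabla\colon W\to W$ a map of degree one. The associated {\em linear complex} has $\bullet$ generators $w\in W$ and $\circ$ generators $o(p)$ for $p\in P$, with
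$$dw=z\nabla w,\qquad d\,o(p)=sp.$$
It may also have a {\em tail}, which is one more $\circ$ generator $o_*$ with $do_*=z\,o(p_*)$ for a basis element $p_*$ of $P$. The $\bullet$ generators lie in bi-degrees $(i,2i+c)$ and the $\circ$ generators in bi-degrees $(i,2i+c+1)$, for a constant $c$.
\end{defn}

Suppose $f\colon W\to P$ has degree one and vanishes on $P$. Then the substitution $w\mapsto w+s\,o(fw)$ replaces $\nabla$ by $\nabla+f$. So outside $P$, the map $\nabla$ matters only mod $P$.

Let $K,K'$ be linear complexes with constants $c,c'$. Since $s^3=0$, a nonzero homogeneous map $K\to K'$ of homological degree $i$ has quantum degree $2i+c'-c$ or $2i+c'-c-2$. We call these maps {\em principal} and {\em secondary}. The differential of $\Hom(K,K')$ sends principal maps to secondary ones. In particular, principal homology classes are the same as principal chain maps.

The coefficient of $z$ is a nondegenerate symmetric trace on $\bar\B$. So over $\F$, the supertrace of a composition is a perfect pairing
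\begin{equation}\label{duality}
H^{i,j}\Hom(K,K')\times H^{-i,-2-j}\Hom(K',K)\to\F.
\end{equation}
It pairs principal classes with secondary ones.

\begin{lemma}\label{normal}
There are linear complexes $M',M'',N'$, independent of $\eps$, with $M_\eps\simeq M'\oplus M''$ and $N_\eps\simeq N'$. They are given by the following data, in which $\mapsto$ denotes $\nabla$.
\begin{enumerate}
\item $M'$ has $P=\kb{p_1,p_2,p_3,p_4}$ and no tail, with
\begin{gather*}
p_1\mapsto v_2,\qquad p_2\mapsto v_3,\qquad p_3\mapsto v_4',\qquad p_4\mapsto v_5',\\
v_2\mapsto v_3\mapsto v_4\mapsto v_5\mapsto0,\qquad v_4'\mapsto v_5+v_5',\qquad v_5'\mapsto v_6\mapsto 0.
\end{gather*}
\item $M''$ has $P=\kb{u_0,u_1,u_2}$ and a tail at $u_0$, with $u_0\mapsto u_1\mapsto u_2\mapsto u_3\mapsto0$.
\item $N'$ has $P=W$ and a tail at $b_4$, with $b_4\mapsto b_5\mapsto b_6\mapsto0$.
\end{enumerate}
Subscripts are homological degrees. The constant $c$ is $0$ for $M',M''$ and $-2$ for $N'$. Under these equivalences $\beta$ becomes zero, and $\alpha$ becomes a principal map $\alpha_\eps$ whose $\bullet$ part satisfies
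\begin{equation}\label{sign}
p_4\longmapsto-\kappa\,b_4,\qquad v_6\longmapsto\eps\kappa\,b_6 .
\end{equation}
\end{lemma}
\pf In $V_n+V_3$ for $n=1$ or $5$, let $w_{ij}=c_i\otimes c_j$ for $i,j\geq0$. Let $P$ be spanned by the $w_{ij}$ with $ij=0$. Put $o(w_{0j})=c_{-1}\otimes c_j$ and $o(w_{i0})=(-1)^ic_i\otimes c_{-1}$. The term $c_{-1}\otimes c_{-1}$ contains a loop. Delooping it and cancelling one generator identifies the two definitions of $o(w_{00})$. It leaves a generator $o_*$ with $do_*=\pm x\,o(w_{00})$, which becomes the tail.

On $c_i\otimes c_{-1}$, the maps $y,z$ of the first column become $0$ and $z-x$. On $c_{-1}\otimes c_j$, those of the second column become $0$ and $z+x$. Omitting terms whose indices are out of range, we get after reduction
$$dw_{ij}=z\big(w_{i+1,j}+(-1)^iw_{i,j+1}\big),\qquad d\,o(p)=sp-z\,o(\rho p).$$
Here $\rho w_{01}=(1+\eps)w_{02}$, $\rho w_{i0}=(1-\eps)w_{i+1,0}$ for odd $i$, and $\rho$ vanishes on the other basis elements. Replacing each $p$ by $p-s\,o(\rho p)$ gives a linear complex. In it $\nabla w_{ij}=w_{i+1,j}+(-1)^iw_{i,j+1}$, except that
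$$\nabla w_{01}=w_{11}-\eps w_{02},\qquad\nabla w_{i0}=\eps w_{i+1,0}-w_{i1}\quad(i\text{ odd}).$$

For $n=1$, take $b_4=w_{00}$, $b_5=w_{01}$ and $b_6=-\eps w_{02}$. For $n=5$, take the basis
\begin{align*}
u_0&=w_{00},&p_1&=w_{01},&v_2&=w_{11}-\eps w_{02},\\
u_1&=w_{10}+w_{01},&p_2&=w_{20}-(1+\eps)w_{02},&v_3&=w_{30}+w_{21}-(1+\eps)w_{12},\\
u_2&=\eps(w_{20}-w_{02}),&p_3&=-\eps w_{30},&v_4&=\eps(w_{40}-w_{22}),\\
u_3&=\eps(w_{30}+w_{21}-w_{12}),&p_4&=-w_{40},&v_4'&=\eps w_{31}-w_{40},\\
v_5&=\eps(w_{41}-w_{32}),&v_5'&=-w_{41},&v_6&=-w_{42}.
\end{align*}
Substitution gives the stated formulas, except that $\nabla u_3=w_{40}$ and $\nabla v_2=v_3-w_{30}$. Both extra terms lie in $P$, and $u_3,v_2$ lie outside $P$, so these terms can be removed.

The map $\beta$ has bi-degree $(0,-2)$, which is neither principal nor secondary for maps $N_\eps\to M_\eps$. So it vanishes. Our cancellations and substitutions involving $\circ$ generators do not change scalar coefficients between $\bullet$ generators. Hence (\ref{sign}) follows from Lemma \ref{ring}. \done

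\begin{lemma}\label{rigid}
Over $\F$, the following hold.
\begin{enumerate}
\item A principal chain endomorphism of $M'$, $M''$ or $N'$ is a scalar if it has homological degree $0$, and is zero if it has degree $\pm1$.
\item Every principal chain map $M''\to M'$ is zero. So is every principal chain map $M''\to N'$ of degree $0$.
\end{enumerate}
\end{lemma}
\pf Let $g$ be a principal chain map of degree $i$. After changing signs by homological degree, we may assume $gd=dg$. Use primes for the target, and put $p_*'=0$ if it has no tail. Write
\begin{gather*}
g(w)=\varphi w+s\,o(\sigma w)+\tau(w)\,s\,o_*',\\
g(o(p))=o(\psi p)+\mu(p)\,o_*',\qquad g(o_*)=o(q)+\nu\,o_*'.
\end{gather*}
Evaluating $gd=dg$ on the three kinds of generators gives
$$\sigma=\varphi\nabla-\nabla'\varphi,\quad\psi=\varphi|_P,\quad\sigma p=\mu(p)p_*',\quad\tau|_P=0,\quad q=0,\quad\varphi p_*=\nu p_*'.$$
So $\varphi(P)\subset P'$. The map $\varphi$ commutes with $\nabla$ mod $P'$ on $W$, and mod $p_*'$ on $P$. If $\varphi=0$, then only $\tau$ can be nonzero. But $\tau$ needs a generator outside $P$ in the source and a tail in the target. In the cases listed, the only such generator is $u_3$, and it has the wrong degree. So it suffices to determine $\varphi$.

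For maps $M''\to M'$ we get $\varphi u_0=0$, and then $\varphi=0$. For maps $M''\to N'$ of degree $0$, we have $\varphi=0$ by degree.

For endomorphisms of $M''$, $\varphi u_0$ is a multiple of $u_0$. This determines $\varphi$ when $i=0$ or $1$. When $i=-1$, we have $\varphi u_a=\lambda u_{a-1}$ for $a=1,2,3$. Then $\nabla u_3=0$ gives $\lambda u_3\in P$, so $\lambda=0$. The same argument applies to $N'$, where $\nabla b_6=0$ gives $\lambda b_6\in\kb{b_4}$.

For endomorphisms of $M'$, write $\varphi p_a=\lambda_ap_{a+i}$, with $p_0=p_5=0$. This determines $\varphi$ on $v_2,v_3,v_4',v_5'$. Note that $P$ is zero in degrees $5$ and $6$.

{\bf Degree $0$.} From $v_2\mapsto v_3$ we get $\lambda_1=\lambda_2$. Both $v_5'$ and $\nabla v_4'$ map to $v_6$, so $\lambda_3=\lambda_4$ and $\varphi v_5=\lambda_3v_5$. Now $\varphi v_4=\lambda_2v_4+\lambda p_4$ for some $\lambda$. Applying $\nabla$ gives $\lambda_2=\lambda_3$ and $\lambda=0$.

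{\bf Degree $1$.} From $v_2\mapsto v_3$ we get $\lambda_1v_4\equiv\lambda_2v_4'$ mod $P$, so $\lambda_1=\lambda_2=0$. Then $\varphi$ kills $v_3,v_4,v_5$, and it kills $v_5'$ because $\varphi p_4=0$. Finally $\lambda_3v_6=\varphi(v_5+v_5')=0$.

{\bf Degree $-1$.} Here $\varphi v_2=0$, so $\varphi v_3=\lambda_2v_2$ lies in $P$ and vanishes. Thus $\varphi v_4=\lambda p_3$ and $\varphi v_5=\lambda v_4'+\lambda'p_4$ for some $\lambda,\lambda'$. Since $\nabla v_5=0$, we get $\lambda=\lambda'=0$. Then $\lambda_4v_4'\equiv\lambda_3v_4$ mod $P$, so $\lambda_3=\lambda_4=0$ and $\varphi=0$. \done

\noindent{\em Proof of Proposition \ref{jump}:}\quad
Write $\bar M=M'\oplus M''$. By Lemma \ref{normal}, for both values of $\eps$ the mod $5$ homology of $\widetilde C(D_\eps)$ is the algebra $\E$ of homotopy classes of endomorphisms of $\bar M\oplus N'$ over $\F$. Twice the dots on $C$ and $C'$ act as left multiplication by $\xi_+$ and right multiplication by $\xi_\eps$, where
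$$\xi_\eps=\begin{pmatrix}-z&0\\ \alpha_\eps&z\end{pmatrix}.$$
By (\ref{sign}), $\alpha_+$ and $\alpha_-$ are linearly independent.

An element of $\E^{i,2i}$ has the form
$$F=\begin{pmatrix}f_M&f\\0&f_N\end{pmatrix},$$
with $f_M,f_N$ principal and $f\colon N'\to\bar M$ secondary. Since $zf=0$,
\begin{equation}\label{products}
\xi_\eps F=\begin{pmatrix}-zf_M&0\\ \alpha_\eps f_M&\alpha_\eps f+zf_N\end{pmatrix},\qquad
F\xi_\eps=\begin{pmatrix}-zf_M+f\alpha_\eps&0\\ f_N\alpha_\eps&zf_N\end{pmatrix}.
\end{equation}
Let $g$ be a principal endomorphism of $\bar M$ of degree $|i|\leq1$. By Lemma \ref{rigid},
\begin{equation}\label{scalar}
\alpha_\eps g=\lambda(g)\alpha_\eps,
\end{equation}
where $\lambda(g)$ is the scalar by which $g$ acts on $M'$. In particular $\lambda(g)=0$ for $i=\pm1$.

The Bockstein map of $\widetilde C(D_\eps)$ vanishes on $\E^{i,2i}$ for $|i|\leq1$. Indeed, secondary classes lift to $\Bbbk$, and so do scalars. By Lemma \ref{rigid}, the only other classes are principal maps $M'\to M''$. Their Bocksteins are secondary classes $M'\to M''$, and these vanish by (\ref{duality}) and Lemma \ref{rigid}(2).

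The mod $5$ homology of $\Xi_\eps(K_1,K_1)$ is $\E\otimes\Lambda(\theta,\theta')$, where $\theta,\theta'$ have bi-degree $(1,2)$. In bi-degree $(1,2)$ it is
$$\E^{1,2}\oplus\theta\E^{0,0}\oplus\theta'\E^{0,0}\oplus\theta\theta'\E^{-1,-2}.$$
Up to units, its Bockstein map there is the direct sum of zero on the last term and of
\begin{align*}
\E^{1,2}&\to\E^{1,0}\oplus\E^{1,0},&F&\mapsto(\xi_+F,\ F\xi_\eps),\\
\E^{0,0}\oplus\E^{0,0}&\to\E^{0,-2},&(F',F'')&\mapsto\xi_+F'-F''\xi_\eps.
\end{align*}

Consider the first map. Here $f_N=0$ by Lemma \ref{rigid}, and $\alpha_+f_M=0$ by (\ref{scalar}). The class $\alpha_+f$ vanishes by (\ref{duality}), since $N'$ has no nonzero principal endomorphism of degree $-1$. The class $f\alpha_\eps$ also vanishes, since by (\ref{scalar}) it pairs to zero with every principal endomorphism of $\bar M$ of degree $-1$. By (\ref{products}), the kernel is defined by $zf_M=0$. So the rank of the first map is independent of $\eps$.

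By (\ref{duality}), the cokernel of the second map is dual to
$$\{F\in\E^{0,0}\mid F\xi_+=0=\xi_\eps F\}.$$
Since $f_N$ is a scalar, (\ref{products}) and (\ref{scalar}) turn these conditions into
$$f_N=0,\qquad\lambda(f_M)=0,\qquad zf_M=0,\qquad f\alpha_+=0,\qquad\alpha_\eps f=0.$$
The first three do not involve $\eps$. By (\ref{duality}), (\ref{scalar}) and Lemma \ref{rigid}(1), the last two are equivalent to $\tr(f\alpha_+)=\tr(f\alpha_\eps)=0$. The class $f$ ranges over the dual of the space containing $\alpha_\pm$. So these equations impose one condition if $\eps=1$, and two independent conditions if $\eps=-1$.

Thus the Bockstein map from bi-degree $(1,2)$ has rank one greater for $\eps=-1$ than for $\eps=1$. This rank is the number of $\Z/5$ summands in bi-degree $(2,2)$. \done

\section{Example}

We apply Theorem \ref{intrinsic} to the four-crossing trefoil diagram of \cite{CK1}. Its Tait graph is a triangle with two positive edges $1,2$, whose third side is doubled into negative edges $3,4$.
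\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccc}
$T$&$\{1,2\}$&$\{1,3\}$&$\{1,4\}$&$\{2,3\}$&$\{2,4\}$\\ \hline
word&$LL\bar d\bar d$&$Ld\bar D\bar d$&$Ld\bar\ell\bar D$&$\ell D\bar D\bar d$&$\ell D\bar\ell\bar D$\\
$(u,v)$&$(2,2)$&$(1,1)$&$(2,1)$&$(-1,1)$&$(0,1)$
\end{tabular}
\end{center}
The gradings allow only one incidence, from $\{1,2\}$ to $\{1,3\}$. The generator $\gamma_{\{1,2\}}$ has empty state and $R=\emptyset$. Adding edge $3$ gives $(\{1,3\},\{1\},\emptyset)=\gamma_{\{1,3\}}$, with the empty determinant $1$ as coefficient. Adding edge $4$ gives $(\{1,4\},\{1\},\emptyset)$. This is the source of a pair matched along edge $3$, so no ladder continues from it. Hence $\del\{1,2\}=\pm\{1,3\}$, and the other three trees generate the reduced homology of the trefoil.

\end{document}
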